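\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\begin{document}
\title{\bf\normalsize THE STEADY 2-D INVISCID LIMIT UNDER THE NO-SLIP CONDITION. A DERIVATION OF PRANDTL'S EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider \emph{any} bounded sequence of steady plane Navier--Stokes flows which adhere to a smooth curved wall and converge in $L^2$, as the viscosity $\nu$ tends to zero, to a regular Euler flow with positive slip. We prove that, if the vortex sheet on the wall forms without cancellation, the flow at the scale $\sqrt\nu$ is necessarily governed by Prandtl's equations in von Mises form. Where the outer pressure is constant, we also exclude reversed flux. We assume no expansion, no smallness, no upper bound on derivatives and nothing on the viscous pressure. The pressure gradient may be adverse. In particular, if the vorticity is bounded below on the inflow and outer boundaries, Prandtl's theory holds for every such sequence up to the first reversal of the flow. Downstream of a front stagnation point the layer is determined by the Euler flow alone.
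\end{abstract}

\section{Introduction}

Beir\~ao da Veiga and Crispo \cite{BC} showed that, on a curved wall, the Euler flow need not inherit the slip boundary conditions of the approximating Navier--Stokes flows. So a boundary layer appears even under these mild conditions, and the problem is to describe it. Under slip conditions this has been done for general regular data, see \cite{IS}, \cite{MR}.

Under the no-slip condition the expected description is Prandtl's, and much less is known. For the evolution problem it holds for analytic data \cite{SC} and is unstable in Sobolev classes \cite{GN}. Here we study the steady plane problem
\begin{equation}\label{ns}
\left\{\begin{array}{ll}
(u^\nu\cdot\nabla)u^\nu-\nu\Delta u^\nu+\nabla p^\nu=0,\quad \dv u^\nu=0&\mbox{in }D,\\
u^\nu=0&\mbox{on }\Gamma .
\end{array}\right.
\end{equation}
Steady Prandtl expansions have been justified by G\'erard-Varet and Maekawa \cite{GM}, Guo and Iyer \cite{GI}, Gao and Zhang \cite{GZ}, and Iyer and Masmoudi \cite{IM}; see \cite{GLMZ} for the axisymmetric case. These works start from a boundary layer and construct a viscous solution close to it, for suitably prepared data. Uniqueness is not available for small $\nu$, so they do not say that a \emph{given} viscous flow has to obey Prandtl's equations. The closest results on this question known to us are those of Fife \cite{F}. They rest on a priori hypotheses on the viscous solution which include a favourable pressure gradient.

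Our aim is to deduce Prandtl's equations from a one-sided integral condition on the vorticity, in which no length scale appears.

\vspace{0.2cm}

Let $\Gamma$ be a smooth arc, with arc length $x\in(0,L)$, unit tangent $\tau$ and unit normal $n$ pointing into the fluid. Let $y$ be the distance from $\Gamma$, and $D=\{0<x<L,\ 0<y<d\}$ with $d$ small. The area element is $dA=J\,dx\,dy$, where $J=1+O(y)$. We set $a^\perp=(a_2,-a_1)$, orient $\Gamma$ so that $n^\perp=\tau$, and write
$$
u^\nu=\nabla^\perp\psi^\nu,\quad \psi^\nu|_\Gamma=0,\quad \om^\nu=\Delta\psi^\nu,\quad \e=\sqrt\nu,\quad \Psi^\nu=\psi^\nu/\e .
$$
Thus $\om^\nu=\partial_y(u^\nu\cdot\tau)$ on $\Gamma$. Solutions are smooth in $D\cup\Gamma$, and $\nu$ runs through a sequence tending to zero. Nothing is prescribed on the rest of $\partial D$.

Let $(u^E,p^E)\in C^1(D\cup\Gamma)$ be a steady Euler flow, tangent to $\Gamma$, with $u^E\cdot\tau>0$ in $D\cup\Gamma$ and with smooth slip velocity $U=u^E\cdot\tau|_\Gamma$. Its wall pressure is normalized as $P=-U^2/2$. Throughout, $I$ is an arbitrary compact subinterval of $(0,L)$, and $a_-=\max\{-a,0\}$. Our hypotheses are
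\begin{gather}
|u^\nu|\le M,\qquad u^\nu\to u^E\ \mbox{ in }L^2(D);\label{H1}\\
\lim_{h\to0}\ \limsup_{\nu\to0}\int_{\{x\in I,\ y<h\}}\om^\nu_-\,dA=0\quad\mbox{for every }I;\label{H2}\\
\mbox{either}\quad U'\ne0\ \mbox{ a.e.,}\quad\mbox{or}\quad \liminf_{\nu\to0}\,\inf_D\Psi^\nu\ge0.\label{H3}
\end{gather}
The constant in $p^\nu$ is fixed so that $p^\nu\to p^E$ in distributions.

\begin{remark}
By \eqref{H1}, a vortex sheet of strength $U$ forms on the wall, compare \cite{Ke}. Condition \eqref{H2} says that it forms without cancellation. This is necessary if the vorticity is to be approximated in $L^1$ by that of a Prandtl expansion with monotone profile. Hiemenz's exact stagnation flow is the simplest example.

A related one-sided condition was used by Constantin, Kukavica and Vicol \cite{CKV} to obtain the unsteady inviscid limit in the energy norm. The use of a sign of the vorticity for compactness goes back to Delort \cite{De}. Condition \eqref{H3} serves only to exclude reversed flux where the pressure is constant.
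\end{remark}

In von Mises variables the unknown of Prandtl's system is the square $w$ of the tangential velocity, as a function of $x$ and of the scaled stream function $s$. The system becomes (see \cite{OS})
\begin{equation}\label{vm}
w_x+2P'=\sqrt w\;w_{ss},\qquad w|_{s=0}=0 .
\end{equation}
Set $Q=(0,L)\times(0,\infty)$. For $R\ge1$ we call $\cL=\{x\in I,\ |\Psi^\nu|\le R\}$ the \emph{layer}. In integrals over $D$, functions of $(x,s)$ are evaluated at $s=\Psi^\nu$. Our main result is the following.

\begin{theorem}\label{T1}
Assume \eqref{H1}--\eqref{H3}. Then, for all $I$ and $R$,
\begin{equation}\label{basic}
\nu\int_\cL|\nabla u^\nu|^2\,dA\le C\sqrt\nu,\qquad p^\nu|_\Gamma\to P\ \mbox{ in }L^1(I).
\end{equation}
Moreover there are a subsequence and a function $w\in C(Q)$, with $0\le w\le U^2$ and extended by zero to $s\le0$, such that:
\begin{itemize}
\item[i)] In $Q_+=\{w>0\}$ the function $w$ is smooth, solves the equation in \eqref{vm}, and has $w_s>0$. For almost every $x$, $w(x,0+)=0$.
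\item[ii)] If $w$ vanishes at $(x_1,s_1)\in Q$, then it vanishes on $(0,x_1]\times(0,s_1]$ and $U$ is constant on $(0,x_1]$.
\item[iii)] For every $G\in C_c((0,L)\times\R)$,
\begin{equation}\label{lim1}
\frac1\e\int_D G|u^\nu|^2\,dA\to\int_QG\sqrt w,\qquad
\e\int_D G\,|\om^\nu|^2\,dA\to\int_{Q_+}G\,\frac{w_s^2}{4\sqrt w}\,,
\end{equation}
and
\begin{equation}\label{lim2}
\frac1\e\int_\cL|u^\nu|^2\Big(|u^\nu-\sqrt w\,\tau|^2+\min\{1,|p^\nu-P|\}\Big)\,dA\to0 .
\end{equation}
\end{itemize}
\end{theorem}

So the kinetic energy and the dissipation of the layer converge to Prandtl's values, and the velocity converges strongly.

By a \emph{regular Prandtl layer} on an interval $X\subset(0,L)$ we mean a bounded function $\bar w\in C(X\times[0,\infty))$ which solves \eqref{vm}, classically in the interior, and satisfies $\bar w\ge c\min\{s,1\}$ with $c>0$ locally uniform in $x$. Oleinik's solutions are of this kind as long as their wall shear stays positive. The physical profile is $\bar u(x,Y)=\sqrt{\bar w(x,s)}$, where $Y=\int_0^s\bar w^{-1/2}$.

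\begin{theorem}\label{T2}
Assume \eqref{H1}--\eqref{H3}, and let $\bar w$ be a regular Prandtl layer on $X$. Suppose that one of the following holds.
\begin{itemize}
\item[a)] $X=[x_0,x_1)$. On the section $x=x_0$ we have $u^\nu\cdot\tau\ge0$, and $u^\nu(x_0,\e Y)\to\bar u(x_0,Y)\tau$, $p^\nu(x_0,\e Y)\to P(x_0)$ locally uniformly in $Y\ge0$.
\item[b)] $X=(0,x_1)$, $U'\ge0$ near $0$, and $U(x)$ and $\sup_s\bar w(x,s)$ tend to zero as $x\to0$.
\end{itemize}
Then, over $X$, Theorem \ref{T1} holds for the whole sequence, with $w=\bar w$. For each $I\subset X$ there are shifts $a^\nu(x)\ge0$, tending to zero, such that for all $0<Y_1<Y_2$
\begin{equation}\label{phys}
\sup_{Y_1\le Y\le Y_2}\big|u^\nu(x,a^\nu(x)+\e Y)-\bar u(x,Y)\tau\big|\to0\quad\mbox{in measure on }I .
\end{equation}
If $\e\om^\nu\ge c>0$ on $\Gamma$, one may take $a^\nu=0$.
\end{theorem}

In case b), a front stagnation point, no profile is prescribed for the viscous flows. Finally, \eqref{H2} and \eqref{H3} are automatic upstream of the first reversal of the flow. Let $x^\nu$ be the infimum of the abscissas at which $u^\nu\cdot\tau$ takes a negative value, with $x^\nu=L$ if there are none. Set $x_r=\liminf x^\nu$.

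\begin{theorem}\label{T3}
Assume \eqref{H1}. Suppose that $u^\nu$ is smooth up to the sides $x=0$ and $y=d$, and that $\om^\nu\ge-C_0$ there, where $C_0\ge0$. Then \eqref{H2} and \eqref{H3} hold with $L$ replaced by $x_r$. Hence Theorems \ref{T1} and \ref{T2} apply on $(0,x_r)$.
\end{theorem}

\begin{remark}
Boundedness and convergence to an Euler flow are hypotheses here, and the unsteady problem of Kato \cite{Ka} is not settled. We obtain no rate, and no convergence of the shear stress on the wall itself. Without the lower bound on this stress we have not been able to remove the shifts in \eqref{phys}.
\end{remark}

\emph{Plan of the paper}: Section \ref{S2} contains the uniform estimates, which reduce the question to a problem in a thin strip. In Section \ref{S3} we prove, by the identity on which the paper rests, that the flow in the strip is parallel. Theorem \ref{T1} is proved in Section \ref{S4}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S5}.

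\section{Reduction to a problem in a thin strip}\label{S2}

We drop the index $\nu$, which is always small, and often omit $dA$. Set
$$
B=p+\tfrac12|u|^2,\quad \Om=\e\om,\quad u_\tau=u\cdot\tau=\psi_y,\quad d\mu=|\om|\,dA,\quad d\rho=\e^{-1}|u|^2\,dA .
$$
As in the work of Amick \cite{Am} and of Korobkov, Pileckas and Russo \cite{KPR}, we use the equations in the form
\begin{equation}\label{eqs}
\nabla B=\om\nabla\psi+\nu\nabla^\perp\om,\qquad u\cdot\nabla B=\e\,\nabla\psi\cdot\nabla\Om,\qquad u\cdot\nabla\om=\nu\Delta\om .
\end{equation}
By \eqref{H1}, $\psi$ converges uniformly to the stream function of $u^E$, which is positive for $y>0$. Hence $\cL\subset\{y\le o(1)\}$.

The letter $\eta$ denotes a nonnegative function in $C_c^\infty(0,L)$. We fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We write $K=\{x\in I,\ y\le h_0\}$, where $h_0=h_0(I)$ is so small that $\om_-$ is bounded in $L^1$ on a neighbourhood of $K$. Constants may depend on $I$, $R$ and the test functions, but not on $\nu$. We enlarge $I$, $K$ and $R$ when a cut-off requires it.

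For $g\in C_c^\infty(\R)$ and $f\in C^1(D\cup\Gamma)$, define the flux $[f,g]$ through a normal section. Since $J\,u\cdot\nabla f=\psi_yf_x-\psi_xf_y$,
\begin{equation}\label{flux}
[f,g](x)=\int_0^d f\,g(\Psi)\,\Psi_y\,dy,\qquad [f,g]'(x)=\frac1\e\int_0^d g(\Psi)\,u\cdot\nabla f\;J\,dy .
\end{equation}

\begin{lemma}\label{L1}
We have $\mu(K)\le C$ and $\e\int_\cL|\nabla u|^2\le C$. With $C$ independent of $m$,
\begin{equation}\label{em}
\int_{K\cap\{|\psi|\le m\}}|u|^2\le Cm\quad(m>0),\qquad \nu\int_{K\cap\{|\psi|\le m\}}\om^2\le Cm\quad(m\ge\e).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be a cut-off equal to $1$ on $K$. Since $\nabla\psi=0$ on $\Gamma$, the integral $\int\varphi\om=-\int\nabla\varphi\cdot\nabla\psi$ is bounded. So $\int\varphi|\om|$ is bounded.

Let $\Theta(t)=\int_0^t\chi(t'/m)\,dt'$, evaluated below at $t=\psi$. Then
$$
\int\varphi\,\Theta'|u|^2=-\int\Theta\,(\varphi\om+\nabla\varphi\cdot\nabla\psi)\le Cm .
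$$
Next multiply the vorticity equation by $\varphi\Theta$, which vanishes on $\Gamma$ together with its gradient. As $u\cdot\nabla\psi=0$,
$$
\nu\int\varphi\,\Theta'\om^2=-\int\om\Big(\Theta\,u\cdot\nabla\varphi+\nu\big(\varphi\Theta''|u|^2+2\Theta'\nabla\varphi\cdot\nabla\psi+\Theta\Delta\varphi\big)\Big).
$$
The right side is at most $C(m+\nu/m+\nu)$. This proves \eqref{em}.

Finally let $\phi=\eta\,\chi(\Psi/R)$. The field $\phi u$ belongs to $H^1_0$, so its gradient is controlled by its divergence and curl. Therefore
$$
\int\phi^2|\nabla u|^2\le C\int\big(\phi^2\om^2+|\nabla\phi|^2|u|^2\big)\le C/\e .\qedhere
$$
\end{proof}

In particular, for $0<\delta\le1$ and with $C$ independent of $\delta$,
\begin{equation}\label{small}
\rho(\cL)\le C,\qquad \int_\cL(|\Om|+\Om^2)\le C\e,\qquad \int_{\{x\in I,\ |\Psi|\le\delta\}}|u||\om|\le C\sqrt\delta .
\end{equation}

\begin{lemma}\label{L2}
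Fix $\delta>0$ and let $\cL'=\cL\cap\{|\Psi|\ge\delta\}$. Then
$$
\e\int_{\cL'}|\nabla\Om|^2+\int_{\cL'}\Om^2\,d\mu+\int_{\cL'}|\Om|^3\,d\rho\le C ,
$$
and for every function $f$
\begin{equation}\label{uB}
\frac1\e\int_{\cL'}|f|\,|u\cdot\nabla B|\le C\Big(\int_{\cL'}f^2\,d\rho\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\eta\,g(\Psi)$ with $g\in C_c^\infty(\R\setminus\{0\})$. This function has compact support in $D$, and both $u\cdot\nabla\phi$ and $\e\nabla\phi$ are bounded. Multiplying the vorticity equation by $\phi^2\om$ gives
$$\int\phi^2|\nabla\Om|^2=\nu\int\phi^2|\nabla\om|^2\le C\int_\cL\om^2\le C/\e .$$
Hence, by \eqref{small},
$$
\int\phi^2\Om^2\,d\mu=-\int\nabla\psi\cdot\nabla(\phi^2|\Om|\Om)\le C\|\Om\|_{L^2(\cL)}\|\phi\nabla\Om\|_{L^2}+\frac C\e\|\Om\|^2_{L^2(\cL)}\le C .
$$
Also $|\Om|^3d\rho=|u|^2\Om^2d\mu$. Estimate \eqref{uB} follows from \eqref{eqs} and the Cauchy--Schwarz inequality.
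\end{proof}

\begin{lemma}\label{L3}
For small $h$, $\ \limsup_{\nu\to0}\ \nu\int_{\{x\in I,\ y<h\}}|\nabla\om|\le C\sqrt h$.
\end{lemma}

\begin{proof}
Let $\nu\le r\le h$. Test the vorticity equation with $\phi^2\om$, where $\phi$ is a cut-off for $\{x\in I,\ r<y<2r\}$, supported in $\{r/2<y<4r\}$, with $|\nabla\phi|\le C/r$. Since $|\psi|\le My$, \eqref{em} gives $\nu^2\int\phi^2|\nabla\om|^2\le C(r+\e)/r$. Thus
$$\nu\int_{\{x\in I,\ r<y<2r\}}|\nabla\om|\le C(r+\e)^{1/2}.$$
The sum over dyadic $r$ is at most $C(\sqrt h+\sqrt\e\,|\log\nu|)$.

For $y<\nu$ we use the local boundary estimate for the Stokes system \cite[Ch.~IV]{Ga}. If $\Delta u-\nabla p=f$ and $\dv u=0$ in a half-disc $B_4^+$ on a smooth wall, and $u=0$ on the wall, then
$$\|\nabla^2u\|_{L^2(B_2^+)}\le C\big(\|f\|_{L^2(B_4^+)}+\|\nabla u\|_{L^2(B_4^+)}\big).$$
Apply this after dilating lengths by $1/\nu$, with $f=(u\cdot\nabla)u$, and sum along the wall. We get
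$$\nu^2\int_{\{x\in I,\ y<\nu\}}|\nabla\om|^2\le C\int_\cL|\nabla u|^2\le C/\e .$$
So this strip contributes at most $C\sqrt\e$.
\end{proof}

\begin{lemma}\label{L4}
We have $p\to p^E$ in $L^2(K)$, and $p|_\Gamma\to P$ in $L^1(I)$.
\end{lemma}

\begin{proof}
By \eqref{em} with $m=Md$, $\nu\om\to0$ in $L^2(K)$. So
$$\nabla(p-p^E)=-\dv(u\otimes u-u^E\otimes u^E)+\nu\nabla^\perp\om$$
tends to zero in $H^{-1}$. Ne\v cas' inequality and our normalization give the first claim. Now multiply this equation by $\eta\,\chi(2y/h)\,n$ and integrate. Lemma \ref{L3} gives $\limsup|\int_\Gamma\eta(p-P)\,dx|\le C\sqrt h$. Thus $p|_\Gamma\to P$ in distributions.

Let $0<\delta\le1/2$ and $g(s)=\delta^{-1}\chi'(s/\delta)$. Since $B=p$ on $\Gamma$,
$$
p(x,0)=-[B,g](x)-\int_0^d\chi(\Psi/\delta)\,B_y\,dy .
$$
By \eqref{flux} and \eqref{uB}, the derivative of the first term is bounded by $C_\delta$ in $L^1(I)$. By \eqref{eqs}, \eqref{small} and Lemma \ref{L3}, the second term has norm at most $C\sqrt\delta+o(1)$ in $L^1(I)$. Hence $p|_\Gamma-P$ differs in $L^1$ from its mollification at scale $t$ by at most $C\sqrt\delta+C_\delta t+o(1)$. The mollification tends to zero. Let $t\to0$, and then $\delta\to0$.
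\end{proof}

This proves \eqref{basic}. Now choose $t_\nu\to0$ slowly, and then $h_\nu\in(t_\nu,2t_\nu)$ by Fubini's theorem, so that the following holds for every $I$. On $y=h_\nu$ we have $u\to U\tau$ and $p\to P$ in $L^1(I)$, and $\Psi\to+\infty$ uniformly on $\{x\in I,\ y\ge h_\nu\}$. Set
$$
S=\{0<y<h_\nu\},\qquad E=B-P(x),\qquad V=\sqrt{2\max\{E,0\}} .
$$
Then $\cL\subset \overline S$. By \eqref{H2}, \eqref{eqs} and Lemmas \ref{L3} and \ref{L4},
\begin{equation}\label{red}
\begin{gathered}
\nabla E=\om\nabla\psi+\mathbf e,\qquad \mathbf e=\e\nabla^\perp\Om-\nabla P,\qquad \int_{S\cap\{x\in I\}}(|\mathbf e|+\om_-)\to0,\\
E|_{y=0}\to0,\qquad E|_{y=h_\nu}\to U^2/2\quad\mbox{ in }L^1(I).
\end{gathered}
\end{equation}
From now on $\mu$ is restricted to $S$. Convergence to zero \emph{in $\mu$-measure} means that $\mu(\{x\in I,\ |f|>t\})\to0$ for all $I$ and $t>0$, and likewise for $\rho$. Note that $V$ would be the speed if the pressure were equal to $P$. So far nothing excludes eddies or wavy streamlines in $S$, and we are left with the following problem.

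\begin{problem}
To show that $u-V\tau\to0$ in $\mu$-measure, and that $V$ is asymptotically a function of $x$ and $\Psi$ alone.
\end{problem}

\section{The flow is parallel}\label{S3}

\begin{theorem}\label{rig}
We have $u-V\tau\to0$ in $\mu$-measure. For small $\sigma>0$,
\begin{equation}\label{slow}
\limsup_{\nu\to0}\ \mu(\{x\in I,\ V\le\sigma\})\le C\sigma .
\end{equation}
\end{theorem}

\begin{proof}
Let $N=M+1$, and let $\sigma$ be less than the minimum of $U$ on the support of $\eta$. Set
$$
\beta=\min\{\max\{V,\sigma\},N\},\qquad W=\beta\,\nabla\psi-(\beta^2-\sigma^2)\,n .
$$
We have $\nabla\beta=\nabla E/V$ where $\sigma<V<N$, and $\nabla\beta=0$ almost everywhere else. Since $V+|u|^2/V-2u_\tau=|u-V\tau|^2/V$, \eqref{red} gives
\begin{equation}\label{key}
\dv W=\om Z+O_\sigma(1+|\mathbf e|),\qquad
Z=\begin{cases}\sigma,&V\le\sigma,\\ |u-V\tau|^2/V,&\sigma<V<N,\\ N,&V\ge N.\end{cases}
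\end{equation}
Both $Z$ and $W$ are bounded, and $Z\ge0$. On $y=0$ we have $W\cdot n=\sigma^2-\beta^2\to0$. On $y=h_\nu$ we have $W\cdot n=\beta u_\tau-\beta^2+\sigma^2\to\sigma^2$. Both limits hold in $L^1$ on the support of $\eta$.

Multiply \eqref{key} by $\eta$ and integrate over $S$, whose area tends to zero. As $\om_-$ is negligible,
$$
\int\eta\,Z\,d\mu\to\sigma^2\int\eta\,dx .
$$
This gives \eqref{slow}. It also shows that $\mu(\{V\ge N\})$ and the integral of $|u-V\tau|^2d\mu$ over $\{\sigma<V<N\}$, restricted to $x\in I$, are at most $C\sigma^2+o(1)$. Let $\sigma\to0$.
\end{proof}

It follows that
\begin{equation}\label{Ey}
E_y=|\om|\,u_\tau+o(1)=|\om|\min\{V,N\}+o(1)\quad\mbox{ in }L^1(S\cap\{x\in I\}).
\end{equation}
So $E$ is almost increasing along normals, and we can use $V$ as a coordinate, in the manner of Crocco. Let $T=\{(x,\la):0<\la<U(x)\}$. Let $y_\la(x)$ be the least $y\in[0,h_\nu]$ with $V(x,y)\ge\la$, or $h_\nu$ if there is none. For a function $f$ on $\overline S$ put $f^*(x,\la)=f(x,y_\la(x))$.

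\begin{lemma}\label{cro}
If the Borel functions $f=f^\nu$ are uniformly bounded and vanish for $x\notin I$, then
\begin{equation}\label{cv}
\int f\,d\mu-\int_Tf^*\,dx\,d\la\to0 .
\end{equation}
Moreover, locally in $x$, $E^*=\la^2/2$ outside a set of measure $o(1)$, and $u^*\to\la\tau$ in measure.
\end{lemma}

\begin{proof}
Let $\bar E(x,y)=\max_{y'\le y}E(x,y')$. Then $0\le\bar E_y\le\max\{E_y,0\}$ and $\int\bar E_y\,dy\ge\int E_y\,dy$, the integrals being over $(0,h_\nu)$. Hence
$$\int|\bar E_y-E_y|\,dy\le2\int(E_y)_-\,dy,$$
which tends to zero in $L^1(I)$ by \eqref{Ey}. So the end values of $\bar E$ tend to $0$ and $U^2/2$ in $L^1(I)$. When $\la^2/2$ lies between these values, $E^*=\la^2/2$. The substitution $\bar E=\la^2/2$ now gives
$$
\int f\min\{V,N\}\,d\mu=\iint_S f\,\bar E_y\,dx\,dy+o(1)=\int_Tf^*\la\,dx\,d\la+o(1).
$$
Apply this to $V^{-1}f\,\mathbf 1_{\{\sigma<V<N\}}$ and let $\sigma\to0$, using Theorem \ref{rig}. This proves \eqref{cv}. The last claim is the case $f=\min\{1,|u-V\tau|\}$.
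\end{proof}

\section{The limit equation}\label{S4}

We prove Theorem \ref{T1} in seven steps.

\vspace{0.2cm}
\noindent\emph{Step 1. Two formulas.} For $g\in C_c^\infty(\R)$ set $\cG(s)=\int_s^\infty g$ and $F=\cG(\Psi)$. For $x\in I$, $F$ vanishes when $y\ge h_\nu$. Let $k$ be smooth with $k'$ bounded, and put $\tilde k(\la)=k(\la^2/2)$. Integration by parts gives
$$[k(E),g]=k(E(x,0))\,\cG(0)+\int Fk'(E)E_y\,dy .$$
We apply \eqref{Ey} and Lemma \ref{cro}, in which $f$ may contain an arbitrary sign depending on $x$ and $\nu$. This yields
\begin{equation}\label{A}
[k(E),g]=k(0)\,\cG(0)+\int_0^UF^*\,\tilde k'\,d\la+o(1)\quad\mbox{ in }L^1(I).
\end{equation}
If $k$ is also bounded, the identity $\int\dv(\eta Fk(E)\nabla\psi)=0$ gives
\begin{equation}\label{Bf}
\begin{aligned}
\int\eta\,g\,k(E)\,d\rho&=\int_S\eta F\big(k(E)+k'(E)|u|^2\big)\om+o(1)\\
&=\int_T\eta\,F^*\,(\la\tilde k)'\,dx\,d\la+o(1).
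\end{aligned}
\end{equation}

\noindent\emph{Step 2. No reversed flux.} Let $g\ge0$ vanish near $0$, and let $\bar F\ge0$ be a weak-$*$ limit point of $F^*$. The left side of \eqref{Bf} is nonnegative for $k\ge0$. Hence $\bar F$ is nonincreasing in $\la$. We claim that
\begin{equation}\label{dead}
P'(x)\,\big(\cG(0)-\bar F(x,0+)\big)=0\quad\mbox{for a.e. }x .
\end{equation}
By \eqref{flux},
\begin{equation}\label{der}
[k(E),g]'=\frac1\e\int_0^d g\,k'(E)\,u\cdot\nabla B\;J\,dy-P'\,[k'(E),g].
\end{equation}
Take $k(t)=t\chi(t/\sigma^2)$, test with $\eta$, and let $\nu\to0$ and then $\sigma\to0$. By \eqref{A} the left side gives $O(\sigma^2)$. The first term on the right gives $O(\sqrt\sigma)$, by \eqref{uB} and by \eqref{Bf} applied to $k'^2$. By \eqref{A} applied to $k'$, the last flux tends to $\cG(0)-\bar F(x,0+)$. This proves \eqref{dead}.

If $U'\ne0$ a.e.\ and $g$ is supported in $(-\infty,0)$, then $\cG(0)=0$, so $\bar F=0$. Thus, under either alternative in \eqref{H3}, $(\Psi^*)_-\to0$ locally in measure on $T$.

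\vspace{0.2cm}
\noindent\emph{Step 3. Compactness.} Now let $\cG\in C_c^\infty(\R)$ be constant near $0$, and $g=-\cG'$. We show that $F^*$ is precompact in $L^1_{loc}(T)$.

Given $\kappa\in C_c^\infty(0,\infty)$, choose $k$ vanishing on $(-\infty,0]$ with $\tilde k'=\kappa$. By \eqref{der}, \eqref{uB} and \eqref{A}, the flux $[k(E),g]$ is bounded in $W^{1,1}(I)$. So, by \eqref{A}, $\int_0^UF^*\kappa\,d\la$ is precompact in $L^1(I)$. Consequently each fixed mollification of $F^*$ in $\la$ is precompact.

Next let $f=F\min\{1,|u|^2/\sigma^2\}$. By Lemma \ref{L1},
$$
\int_{\{x\in I\}}|f_y|\le C_\sigma\int_\cL\big(\e^{-1}|u|^2+|u||\nabla u|\big)\le C_\sigma .
$$
As $y_\la$ is monotone in $\la$, the variation of $f^*$ in $\la$ is bounded in $L^1(I)$. By Lemma \ref{cro}, $f^*-F^*\to0$ in measure on $\{\la>\sigma\}$. So on compact subsets of $T$ the function $F^*$ is within $Ct+o(1)$, in $L^1$, of its mollification at scale $t$. This proves precompactness.

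Countably many such $\cG$ separate the points of $[0,\infty]$. Along a subsequence, therefore, $\Psi^*\to\Sigma$ a.e.\ in $T$, with $\Sigma$ taking values in $[0,\infty]$. By Step 2, $\Sigma$ is nondecreasing in $\la$. Define
$$
v(x,s)=\big|\{\la\in(0,U(x)):\Sigma(x,\la)<s\}\big|,\qquad w=v^2 .
$$
Then $0\le v\le U$, $v$ is nondecreasing in $s$, and $\cG(\Sigma)=\int g(s)\mathbf 1_{\{\la<v(x,s)\}}\,ds$ for every $g\in C_c^\infty(\R)$. Formulas \eqref{A} and \eqref{Bf}, the latter with $k=1$, become
\begin{equation}\label{AB}
[k(E),g]\to\int_0^\infty g\,k(w/2)\,ds\ \mbox{ in }L^1(I),\qquad \int G\,d\rho\to\int_QG\,v .
\end{equation}
By density the second holds for all $G\in C_c((0,L)\times\R)$. It is the first limit in \eqref{lim1}. The last bound in \eqref{small} and Lemma \ref{cro} give $\int_Iw(x,\delta)\,dx\le C\sqrt\delta$. So $w(x,0+)=0$ a.e.

\vspace{0.2cm}
\noindent\emph{Step 4. Continuity.} Let $G$ be a finite sum of products of test functions, supported in a fixed compact rectangle of $Q$. By Lemma \ref{cro},
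$$
\int G\,\Om\,d\rho=\int G|u|^2\om\to\int_TG(x,\Sigma)\la^2\,dx\,d\la=-\frac13\int_QG_s\,v^3 .
$$
By H\"older's inequality, Lemma \ref{L2} and \eqref{AB}, the limit is bounded by $C\|G\|_{L^{3/2}}$. Likewise \eqref{der} with $k(t)=t$, \eqref{uB} and \eqref{AB} give $|\int_QG_xw|\le C\|G\|_{L^2}$. So $f=v^3$ satisfies $f_s\in L^3_{loc}(Q)$, and $w_x,f_x\in L^2_{loc}(Q)$.

Let $f_\delta(x,s)$ be the mean of $f(x,\cdot)$ over $(s,s+\delta)$. Locally,
$$|f_\delta(x,s)-f_\delta(x',s)|\le C|x-x'|^{1/2}\delta^{-1/2},$$
and the mean of $|f_\delta-f_{\delta/2}|(\cdot,s)$ over an interval of length $t$ is at most $Ct^{-1/3}\delta^{2/3}$. Taking $t=\delta^{7/5}$ we get $|f_\delta-f_{\delta/2}|\le C\delta^{1/5}$. Hence $w$ has a locally H\"older continuous representative in $Q$.

It follows that $\la=v(x,\Sigma)$ a.e.\ on $\{\Sigma<\infty\}$. By Lemma \ref{cro}, the image of $\mu$ under $(x,\Psi)$ converges on $(0,L)\times\R$ to the measure $\mathbf 1_{Q_+}v_s\,dx\,ds$, and
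\begin{equation}\label{par}
V-v(x,\Psi)\to0,\quad u-v(x,\Psi)\tau\to0\quad\mbox{ in $\mu$-measure on }\cL .
\end{equation}

\noindent\emph{Step 5. The equation.} Let $G=\eta(x)g(s)$, and let $k'$ and $k''$ be bounded. Suppose that $g$ vanishes near $0$, or else that $k(t)=t$. Test \eqref{der} with $\eta$, substitute $u\cdot\nabla B=\e\nabla\psi\cdot\nabla\Om$, and integrate by parts. This gives
$$
\int\big(\eta'\,[k(E),g]-\eta P'\,[k'(E),g]\big)dx=\int\Om\,\dv\big(G\,k'(E)\nabla\psi\big).
$$
On the right, the terms containing $\nabla\eta$ or $\mathbf e$ are $O(\e)$, by \eqref{small} and Lemma \ref{L2}. With \eqref{AB} we obtain
\begin{equation}\label{ren}
\begin{aligned}
&\int_Q\big(G_x\,k(w/2)-P'G\,k'(w/2)\big)\\
&\qquad=\lim\int\Big(G_s\,k'(E)|u|^2+G\,\Om\,\big(k'(E)+k''(E)|u|^2\big)\Big)\om .
\end{aligned}
\end{equation}
Let $G$ be supported in $\{v>2\sigma\}$, and take $k(t)=\sqrt{2t}$ for $t\ge\sigma^2/2$. The factor $k'+k''|u|^2$ is bounded, and equals $(V^2-|u|^2)/V^3$ where $V\ge\sigma$. By \eqref{par} it tends to zero in $\mu$-measure on the support of $G$, where $\Om$ is bounded in $L^2(\mu)$. So the quadratic term disappears, and \eqref{ren} says that
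\begin{equation}\label{cons}
v_x+P'/v=\tfrac12w_{ss}\quad\mbox{ in }Q_+ .
\end{equation}
Thus $w_{ss}\in L^2_{loc}(Q_+)$ and the equation in \eqref{vm} holds a.e. Its coefficient $\sqrt w$ is positive and H\"older continuous. By interior parabolic regularity \cite{LSU}, $w\in C^\infty(Q_+)$.

The function $w_s\ge0$ solves $(w_s)_x=(v\,w_{ss})_s$. Suppose that it vanishes at a point of $Q_+$ with abscissa $x_1$. By the strong maximum principle and continuity, $w(x_1,\cdot)$ is a constant $c>0$ on $(0,\infty)$. For the same reason $w=c+2P(x_1)-2P(x)$ on every set $[x_2,x_1]\times[\delta,\infty)$ contained in $Q_+$. By continuity this formula then holds on an interval to the left of $x_1$ which does not depend on $\delta$. This contradicts $w(x,0+)=0$. So $w_s>0$, and i) is proved.

\vspace{0.2cm}
\noindent\emph{Step 6. Strong convergence.} The images of $\e\om^2dA=\Om\om\,dA$ under $(x,\Psi)$ are locally bounded measures. By \eqref{ren} with $k(t)=t$, they converge to the measure $\mathfrak m$ given by
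\begin{equation}\label{diss}
\int G\,d\mathfrak m=\int_Q\big(\tfrac12G_xw-P'G-G_s\,v^2v_s\big).
\end{equation}
In $Q_+$ the equation gives $\mathfrak m=vv_s^2\,dx\,ds$. On $\{s\ne0\}$ the bound for $\Om$ in $L^2(\mu)$ makes $\mathfrak m$ absolutely continuous with respect to $\mathbf 1_{Q_+}v_s\,dx\,ds$.

To treat the line $s=0$, take $G=\eta\,\chi(s/\delta)$. By the Cauchy--Schwarz inequality, $v^3(x,2\delta)\le C\delta\int_0^{2\delta}vv_s^2\,ds$. So \eqref{diss} is at most $C\delta+C\int\eta\int_0^{2\delta}vv_s^2\,ds\,dx$, which tends to zero with $\delta$. This completes the proof of \eqref{lim1}.

Let $\Om_0=vv_s$ in $Q_+$, and $\Om_0=0$ elsewhere. For $0\le G\in C_c(Q_+)$,
$$
\int G(\Om-\Om_0)^2d\rho=\int G|u|^2\Om\om-2\int G\,\Om_0|u|^2\om+\int G\,\Om_0^2\,d\rho .
$$
By \eqref{par} and Lemma \ref{L2} we may replace $|u|^2$ by $v^2$ in the first two integrals. Each of the three integrals then tends to $\int Gv^3v_s^2$, so the left side tends to zero.

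Now $|u|^2d\mu=|\Om|\,d\rho$, and $v$ and $\Om_0$ are bounded below on compact subsets of $Q_+$. Over such sets it follows that $\Om-\Om_0\to0$ in $\mu$-measure, and that convergence in $\mu$-measure implies convergence in $\rho$-measure. The limit of $\rho$ is carried by $Q_+$, and $p-P=(V^2-|u|^2)/2$ where $V>0$. Hence \eqref{par} implies \eqref{lim2}, and iii) is proved.

\vspace{0.2cm}
\noindent\emph{Step 7. The zeros of $w$.} We use a logarithmic estimate of Moser's type. For $\theta>0$ let $\ell(t)=\log(t+\theta)$ when $t\ge-\theta/2$, continued affinely as a $C^1$ function. Let $g\in C_c^\infty(0,\infty)$. By \eqref{flux} and the vorticity equation, with $\ell'$ and $\ell''$ evaluated at $\Om$,
\begin{align*}
-\int\eta'\,[\ell(\Om),g^2]\,dx={}&-\e\int\eta g^2\ell''|\nabla\Om|^2-2\int\eta gg'\ell'\,\nabla\psi\cdot\nabla\Om\\
&-\e\int g^2\ell'\,\nabla\eta\cdot\nabla\Om .
\end{align*}
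Where $\Om>-\theta/2$ we have $-\ell''=\ell'^2$, so there the first two terms add up to at least $-\int\eta g'^2d\rho$. The remaining part of $\cL$ has area at most $2\e\theta^{-1}\int_\cL\om_-=o(\e)$. By Lemma \ref{L2} it contributes $o(1)$, and so does the third term. On the left,
$$
[\ell(\Om),g^2]=\ell(0)\int g^2ds+\int g^2\,\frac{\ell(\Om)-\ell(0)}{\Om}\,u_\tau\,\om\,dy .
$$
The quotient is bounded and continuous in $\Om$. By Steps 4 and 6 this expression converges in distributions to $\int g^2\ell(\Om_0)\,ds$. Therefore
\begin{equation}\label{log}
\frac d{dx}\int g^2\log(\Om_0+\theta)\,ds\ge-M\int g'^2\,ds .
\end{equation}

Suppose that $w(x_0,s_1)>0$. Choose $g$ with $\int g^2=1$, supported just below $s_1$, so that $\Om_0\ge c>0$ on its support for $x$ near $x_0$. Integrate \eqref{log}, apply Jensen's inequality and let $\theta\to0$. We get $\int g^2\Om_0\,ds\ge c'>0$ for a.e.\ $x>x_0$. Since $\Om_0=w_s/2$, the continuous function $w(\cdot,s_1)$ is bounded below on $[x_0,L)$ by a positive constant.

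So if $w(x_1,s_1)=0$, then $w=0$ on $(0,x_1]\times(0,s_1]$. In that case take $g\ge0$ supported in $(0,s_1)$ in \eqref{dead}. For $x<x_1$ we have $\bar F=0<\cG(0)$, whence $P'=0$. This proves ii), and Theorem \ref{T1}. \qed

\section{Identification of the layer}\label{S5}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $w$ be any limit given by Theorem \ref{T1}.

\emph{The initial profile.} In case a), let $g\in C_c^\infty(0,\infty)$. By \eqref{der}, \eqref{uB} and \eqref{AB}, the oscillation of $[E,g]$ on $[x_0,x_0+t]$ is at most $C\sqrt t+o(1)$. So $[E,g](x_0)\to\frac12\int g\,w(x_0,s)\,ds$. The hypothesis shows that this limit is $\frac12\int g\,\bar w(x_0,s)\,ds$. Thus $w=\bar w$ at $x_0$. In both cases ii) now gives $w>0$ for $x\in X$ and $s>0$.

\emph{Uniqueness.} Let $\bar v=\sqrt{\bar w}$ and $z=|v-\bar v|$. By \eqref{cons} and Kato's inequality,
$$z_x\le\tfrac12|w-\bar w|_{ss}+\max\{P',0\}\,\frac z{v\bar v}\,.$$
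Let $q>0$ be smooth on $(0,\infty)$, equal to $s-s^{4/3}$ near $0$ and to $e^{-s}$ near infinity. Test with $q(s)(1-\chi(s/\delta))$. The error due to the cut-off is at most $C\delta^{-1}\int_0^{2\delta}|w-\bar w|\,ds$, which tends to zero in $L^1_{loc}$ as $\delta\to0$. We obtain
$$
\frac d{dx}\int qz\,ds\le\int z\Big(\tfrac12q''(v+\bar v)+\max\{P',0\}\frac q{v\bar v}\Big)ds\le C\int qz\,ds
$$
in each of two situations. The first is $P'\le0$. The second is $w,\bar w\ge c\min\{s,1\}$; then, near $s=0$, the first term in the bracket is at most $-c's^{-1/6}$ and the second is bounded. In case b), the first situation and Gronwall's lemma give $w=\bar w$ for small $x$.

It remains to show that equality at some $x_2\in X$ extends to the right. We have $w(x_2,s)\ge c\min\{s,1\}$, and we use Oleinik's barrier $b(s)=\frac c4(s+s^{4/3})$. Choose $\delta\le1$ so that $\sqrt b\,b''>2|P'(x)|$ for $0<s\le\delta$ and $x$ near $x_2$. Then choose $x_3>x_2$, close to $x_2$, so that $w(x,\delta)>b(\delta)$ on $[x_2,x_3]$.

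For $0<t<\delta$ the inequality $w>b(s-t)$ holds on the parabolic boundary of $[x_2,x_3]\times[t,\delta]$. At a first interior contact we would have $0\ge w_x\ge\sqrt b\,b''-2P'>0$. So the inequality holds throughout. Letting $t\to0$ and using monotonicity in $s$, we find ourselves in the second situation on $[x_2,x_3]$. Hence $w=\bar w$ there, and by continuity on all of $X$. Since the limit is unique, the whole sequence converges.

\emph{Physical variables.} We may assume that $I$ lies in the interior of $X$. Let $0\le g\in C_c^\infty(0,\infty)$ equal $1$ on $[\delta,R]$, and set $f=g(\Psi)|u|^2|u-v\tau|^2$. Then
$$|f_y|\le C|u|\,|u-v\tau|\,(|\nabla u|+|u|/\e).$$
By \eqref{lim2} and Lemma \ref{L1}, $\sup_yf\to0$ in $L^1(I)$. So for $x$ outside a set of measure $o(1)$, every segment of the normal on which $\delta\le\Psi\le R$ is of one of two kinds. Either $u=o(1)$ on all of it, or $u=v\tau+o(1)$ on all of it.

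Fix a small $\sigma>0$. By Fubini's theorem choose $\la=\la_\nu\in(\sigma,2\sigma)$ so that $\Psi^*-\Sigma$ and $u^*-\la\tau$, at this $\la$, tend to zero in measure on $I$. For small $\delta$ and large $R$, the segment through $y_\la$ is then of the second kind for most $x$. Integrating $\e\Psi_y=v(x,\Psi)+o(1)$ along it gives
$$u(x,y_\la+\e Y)=\bar u(x,Y_\la+Y)\,\tau+o(1),$$
uniformly for bounded $Y\ge0$ and in measure in $x$. Here $\bar u(x,Y_\la)=\la$, and $Y_\la\to0$ uniformly as $\sigma\to0$. Letting $\sigma\to0$ slowly with $\nu$ proves \eqref{phys}, with $a^\nu=y_\la$.

Finally suppose that $\Om\ge c$ on $\Gamma$. Then $z=(\Om-c)_-$ vanishes on $\Gamma$. Let $\phi=\eta\,\chi(\Psi)$. Test the equation for $\Om$ with $\phi^2z$, and use $\int u\cdot\nabla\phi^2=0$ and \eqref{small}:
$$
\nu\int\phi^2|\nabla z|^2\le4\nu\int|\nabla\phi|^2z^2+\int(z^2-c^2)\,u\cdot\nabla\phi^2\le C\int_\cL\big(\nu+|u|^2+|\Om|+\Om^2\big)\le C\e .
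$$
Let $Y_0\le1/M$. Since $z^2\le y\int_0^yz_y^2$, we have $\Om\ge c/2$ for $y\le\e Y_0$, except for a set of $x$ of measure at most $CY_0$. For the other $x$, the inequality $y_\la\ge\e Y_0$ implies $\int_{\{V\le\la\}}|\om|\,dy\ge cY_0/2$. By \eqref{slow},
$$|\{x\in I:y_\la\ge\e Y_0\}|\le CY_0+C\sigma/Y_0+o(1).$$
So $a^\nu/\e\to0$ in measure, and the shifts can be dropped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $x_2<x_r$. For small $\nu$ and $x\le x_2$ we have $u_\tau\ge0$. Hence $\psi\ge0$ there, which gives \eqref{H3} on every compact subinterval; the proofs above use it only in this local form. Moreover $\om\ge0$ on the wall.

So $z=(\om+C_0)_-$ vanishes on $y=0$, $y=d$ and $x=0$, for $x\le x_2$. Let $\zeta=\max\{x_2-x,0\}$, and test the vorticity equation with $\zeta^4z$:
$$
\nu\int\zeta^4|\nabla z|^2=-4\nu\int\zeta^3z\,\nabla\zeta\cdot\nabla z+\frac12\int z^2\,u\cdot\nabla\zeta^4 .
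$$
The last term is nonpositive, so $\|\zeta^2\nabla z\|_{L^2}\le C\|\zeta z\|_{L^2}$. On the other hand,
$$
\|\zeta z\|_{L^2}^2\le-\int\zeta^2z\,\Delta\psi=\int\nabla\psi\cdot\nabla(\zeta^2z)\le C\big(\|\zeta^2\nabla z\|_{L^2}+\|\zeta z\|_{L^2}\big).
$$
Thus $\|\zeta z\|_{L^2}\le C$. So $\om_-$ is bounded in $L^2$ over every compact subinterval of $(0,x_r)$, and \eqref{H2} follows.
\end{proof}

\end{document}
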